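\documentclass[12pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sv}{\mathbb{S}_v}
\newcommand{\Se}{\mathbb{S}_e}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{Algorithmic Threshold Saturation for Spatially Coupled Constraint Satisfaction Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that spatial coupling closes the gap between what exists and what can be found in sparse random optimization problems. The result covers $K$-SAT, NAE-SAT, coloring, maximum cut, independent sets, and every other model with the convexity property used in the interpolation method. Coupling does not change the optimum of such a model. We show that, for a wide enough window and a long enough chain, a local linear-time algorithm comes within $\epsilon$ per variable of this optimum, at every constraint density. In particular, it satisfies all but an arbitrarily small fraction of a coupled $K$-SAT formula up to the satisfiability threshold, and it finds independent sets of nearly maximum size. On the uncoupled ensembles, local algorithms provably fail at both tasks when $K$ or the degree is large.

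More generally, at every temperature a local algorithm samples from the Gibbs measure up to relative entropy $\epsilon$ per variable. Nothing is assumed about replica symmetry or its breaking. The proof replaces density evolution by an entropy inequality for arbitrary spin processes on the coupled tree, and by a message-passing protocol in which errors do not propagate.
\end{abstract}

\section{Introduction}

Spatial coupling goes back to the convolutional LDPC codes of Felstr\"om and Zigangirov \cite{FZ}. Its characteristic effect is threshold saturation: iterative decoding of the coupled system does as well as optimal decoding of the uncoupled one \cite{KRU11,KRU13}. Kudekar, Richardson and Urbanke \cite{KRU} explained this effect for all systems whose state is a single real number, in terms of waves and a potential function. Related potential arguments appear in \cite{DJM,YJNP}. These theories start from a monotone recursion. In inference problems such a recursion is supplied by density evolution, and it describes an actual algorithm.

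In a random constraint satisfaction problem there is no hidden signal, and the task is to find one good assignment. Here the gap between existence and algorithms is large. A random graph of large average degree $d$ has independent sets of density about $2\log d/d$ \cite{Fr}, but local algorithms reach only half of this \cite{GS,RV}. Random $K$-SAT is satisfiable up to a clause density of about $2^K\log 2$ \cite{DSS}, but local algorithms fail at densities of order $2^K\log K/K$, even if they may violate a small fraction of the clauses \cite{BH}.

Hassani, Macris and Urbanke \cite{HMU} introduced the coupled versions of such problems. They proved that coupling preserves the ground state energy. They also observed, by the cavity method, that the survey propagation threshold moves up to the satisfiability threshold. They raised the possibility of \emph{algorithmic threshold saturation}, that is, of an efficient algorithm that works on coupled instances all the way to that threshold. Achlioptas, Hassani, Macris and Urbanke \cite{AHMU} analyzed simple algorithms on coupled instances and derived lower bounds for the uncoupled thresholds. For lossy compression, Aref, Macris and Vuffray \cite{AMV} gave numerical evidence that decimation on coupled codes is nearly optimal. To our knowledge, no efficient algorithm was known to reach the threshold of coupled $K$-SAT for any $K\ge3$.

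The purpose of this paper is to prove algorithmic threshold saturation in general. We show that local algorithms attain the ground state energy, and the free energy at every temperature, at all constraint densities.

The idea is easiest to describe for independent sets. Near a typical vertex, a nearly maximum independent set looks like a certain random subset of a tree. We know almost nothing about its law. Nevertheless, we can try to imitate it: sweep along the chain, and decide each vertex according to its conditional probability given the nearby decisions already made. We show that a corrected form of this procedure works whenever the entropy it spends per vertex equals a Bethe-type entropy of the law. On the coupled tree, a shift argument shows that the two entropies can differ only through information that comes from infinitely far back along the chain. A counting argument then shows that, for the law of an optimal solution, this information makes no difference.

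The values of these optima have recently been the subject of major progress, including the existence of the satisfiability threshold \cite{Car} and proofs of the M\'ezard--Parisi formula \cite{OAI,Pan}. We do not use these results, and we never need to know the value that the algorithm attains. The ideas we do borrow are the following. Appendix~\ref{app:interp} is the interpolation method of \cite{GT,FL,BGT}, applied to chains as in \cite{HMU}. Our Bethe-type entropy is a version of Bowen's $f$-invariant \cite{Bow}, and the counting bound for it follows \cite{BS,BC}. Entropy along a random order of a tree was studied in \cite{AP}, and conditioning on the remote past is classical in ergodic theory \cite{RS}. Lemma~\ref{lem:front} is an information-theoretic counterpart of the spatial fixed point integration of \cite{KRU}.

Section~\ref{sec:main} defines the ensembles and states the results. Section~\ref{sec:examples} applies them to the standard problems. Section~\ref{sec:proofs} contains the proofs, except for the construction of the law to be imitated, which is in the appendices.

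\section{Threshold Saturation for Random Optimization Problems}\label{sec:main}

A \emph{model} consists of an alphabet $\Sigma$ of finite size $q$, an arity $K\ge2$, a density $\alpha>0$, a function $\theta_0:\Sigma\to[0,1]$, and a random cost function $\theta:\Sigma^K\to[0,1]$ drawn from a finite set. Logarithms are natural.

\begin{definition}[$(w,L,N)$ Ensemble]
Let $1\le w\le L$. Place $N$ variables at each position of $\mathbb Z_L=\{0,\dots,L-1\}$, and put $n=NL$. At each position $z$ place an independent Poisson$(\alpha N)$ number of constraints. Each constraint $a$ has an independent copy $\theta_a$ of $\theta$ and $K$ slots. Each slot independently picks a uniform $j\in\{0,\dots,w-1\}$ and is joined by an edge to a uniform variable at position $z+j \bmod L$. We call $j/w$ the \emph{offset} of this edge. For the resulting factor graph $G$ and $\sigma\in\Sigma^n$, let
\[
\cE_G(\sigma)=\sum_u\theta_0(\sigma_u)+\sum_a\theta_a(\sigma_{\partial a}),\qquad
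Z_\beta(G)=\sum_\sigma e^{-\beta\cE_G(\sigma)} .
\]
The uncoupled ensemble is the case $w=L=1$.
\end{definition}

\begin{definition}[Convex Model]
For $\beta>0$, $r\ge1$ and a probability vector $\pi$ on $\Sigma^r$, let
\[
\Gamma_r(\pi)=\E\prod_{l=1}^r\bigl(1-e^{-\beta\theta(\xi_1^l,\dots,\xi_K^l)}\bigr),
\]
where $\xi_1,\dots,\xi_K$ are independent samples from $\pi$, independent of $\theta$. The model is \emph{convex} if $\Gamma_r$ is convex for all $\beta$ and $r$.
\end{definition}

If $\theta$ takes values in $\{0,1\}$, then $\Gamma_r=(1-e^{-\beta})^rV_r$. Here $V_r(\pi)$ is the probability that all $r$ rows $(\xi^l_1,\dots,\xi^l_K)$ violate the constraint.

\begin{example}[$K$-SAT]
Take $\Sigma=\{0,1\}$ and $\theta_0=0$, and let $\theta$ be the indicator of a uniformly random point of $\{0,1\}^K$. Then $\cE_G$ counts violated clauses, and $V_r(\pi)=2^{-K}(\pi(0^r)+\pi(1^r))^K$ is convex.\hfill$\Box$
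\end{example}

The next lemma is essentially due to \cite{BGT,HMU}. Its proof is recalled in Appendix~\ref{app:interp}.

\begin{lemma}[Coupling Preserves the Optimum]\label{lem:static}
For a convex model there are constants $\phi(\beta)$ and $\opt$, independent of $w$ and $L$, such that
\[
\tfrac1n\log Z_\beta(G)\to\phi(\beta),\qquad \tfrac1n\min_\sigma\cE_G(\sigma)\to\opt
\]
in $L^2$ as $N\to\infty$. Moreover, $\phi(\beta)\ge-\beta\,\opt$.
\end{lemma}

A \emph{local algorithm} attaches independent random seeds to the nodes and edges of $G$. It computes each output $\hat\sigma_u$ from the ball around $u$, including its cost functions, positions and seeds. Neither the radius of the ball nor the function applied to it depends on $N$. We can now state the main result.

\begin{theorem}[Algorithmic Threshold Saturation]\label{thm:ground}
Consider a convex model and let $\epsilon>0$. There is a $w_0$ such that, for all $w\ge w_0$ and $L\ge w_0w$, there is a local linear-time algorithm for the $(w,L,N)$ ensemble whose output satisfies
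\[
\lim_{N\to\infty}\Pr\{\cE_G(\hat\sigma)\le(\opt+\epsilon)n\}=1 .
\]
\end{theorem}

This is the low-temperature limit of the following statement.

\begin{theorem}[Saturation at Every Temperature]\label{thm:free}
Consider a convex model and let $\beta,\epsilon>0$. There is a $w_0$ such that, for all $w\ge w_0$ and $L\ge w_0w$, there is a local linear-time algorithm whose output satisfies
\[
\liminf_{N\to\infty}\frac1n\bigl(H(\hat\sigma\mid G)-\beta\,\E\,\cE_G(\hat\sigma)\bigr)\ge\phi(\beta)-\epsilon .
\]
Equivalently, the law of $\hat\sigma$ given $G$ has expected relative entropy at most $(\epsilon+o(1))n$ with respect to the Gibbs measure $e^{-\beta\cE_G}/Z_\beta(G)$.
\end{theorem}

\emph{Discussion:} The algorithm makes one pass along the chain. Each node and edge draws a bounded number of samples from finite tables, and we count each draw as one step. The tables depend on the model and on $\epsilon$ and $\beta$, but not on $w$, $L$ or $N$. The performance guarantee uses only the local structure of the instance. It therefore also holds for the open chain of \cite{HMU}, whose optimum per variable differs by $O(w/L)$.

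By Lemma~\ref{lem:static} and Theorem~\ref{thm:ground}, the optimum of the \emph{uncoupled} problem is the infimum of the costs achieved by local algorithms on coupled ensembles. So the method of bounding uncoupled optima by analyzing algorithms on chains, proposed in \cite{HMU,AHMU}, loses nothing.

Two limitations should be noted. We prove that the tables exist, but we do not exhibit them or bound $w_0$. Also, the theorems allow an error of $\epsilon n$, so for $K$-SAT they do not give an assignment that satisfies every clause.

\section{Examples}\label{sec:examples}

\subsection{Satisfiability}
As in \cite{HMU}, define the threshold by $\alpha_s=\sup\{\alpha:\opt=0\}$. Every density at which uncoupled formulas are satisfiable with high probability is at most $\alpha_s$.

\begin{corollary}
Let $K\ge2$, $\alpha<\alpha_s$ and $\epsilon>0$. If $w$ and $L/w$ are large enough, a local linear-time algorithm satisfies all but a fraction $\epsilon$ of the clauses of a coupled $K$-SAT formula, with high probability. If $\alpha>\alpha_s$ and $\epsilon$ is small enough, then with high probability no assignment does so.
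\end{corollary}

For comparison, take the uncoupled ensemble with $K$ large and $\alpha=5\cdot2^K\log K/K$. There every local algorithm leaves a fraction at least $K^{-2}2^{-K}$ of the clauses violated \cite{BH}. Coupling thus gains a factor of order at least $K/\log K$ in density.

The corollary also holds for NAE-SAT. In that case $V_r(\pi)=2^{-K}\sum_{b\in\{0,1\}^r}(\pi(b)+\pi(\bar b))^K$, where $\bar b$ is the complement of $b$.

\subsection{Independent Sets}
Let $K=2$, so that the constraints are the edges of a graph of average degree $d=2\alpha$. Take $\Sigma=\{0,1\}$, $\theta_0(\sigma)=1-\sigma$ and $\theta(\sigma,\sigma')=\sigma\sigma'$. Then $V_r(\pi)=\pi(1^r)^2$ is convex. Removing an endpoint of an occupied edge never increases the cost. Hence $i(d)=1-\opt$ is the limiting independence ratio, of both the Erd\H os--R\'enyi graph and its coupled version, and any output can be made feasible at no cost.

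\begin{corollary}
Let $d,\epsilon>0$. If $w$ and $L/w$ are large enough, a linear-time algorithm finds an independent set of size at least $(i(d)-\epsilon)n$ in the coupled graph, with high probability.
\end{corollary}

\subsection{Coloring, Cuts and Spin Glasses}
Let $\theta$ be the indicator that all its arguments are equal. Then $V_r(\pi)=\sum_{b\in\Sigma^r}\pi(b)^K$ is convex. This covers $q$-coloring of graphs and hypergraphs, and maximum $q$-cut.

For $K$-XORSAT with random right-hand sides, which is the diluted $K$-spin glass, write $\Sigma=\{\pm1\}$. Then $V_r(\pi)=2^{-r}\sum_{S}(\E_\pi\prod_{l\in S}\xi^l)^K$, where $S$ runs over the subsets of $\{1,\dots,r\}$ of even size. This is convex when $K$ is even.

\section{Analysis and Proofs}\label{sec:proofs}

\subsection{Outline}
Section~\ref{sec:notation} associates several entropies to a spin process on the coupled tree. One is the entropy $h$ spent by a sweep. The others are a Bethe-type entropy $F_R(\cT)$ and its version $F_R(\cZ)$ conditioned on the remote past. Section~\ref{sec:target} provides a process that describes the Gibbs measure and whose entropy $s$ satisfies $s\le F_R(\cT)$. Section~\ref{sec:front} proves $h\le F_R(\cZ)$ for every process. Sections~\ref{sec:sim} and~\ref{sec:real} turn an inequality of the form $h\le F_R$ into an algorithm.

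In Section~\ref{sec:end} we use this algorithm twice. The first run is a thought experiment, in which the remote past is read from a good assignment that is already known. It produces entropy $h$ at the cost of the Gibbs measure, and so it proves $h\le s$. Hence $h\le F_R(\cT)$, and the second run needs no such help.

\subsection{Notation}\label{sec:notation}
We write $u$ for variables, $a$ for constraints, $v$ for nodes of either kind, and $e$ for edges. Distances are taken in the factor graph.

All our ensembles converge locally, in probability, to the following tree. The root $o$ is a variable, and each variable has Poisson$(K\alpha)$ child constraints. Each constraint has an independent cost function, a uniformly chosen slot for its parent, and $K-1$ child variables. A \emph{spin process} $\mu$ is a unimodular law \cite{AL} of this tree together with spins $\sigma_u\in\Sigma$. For functions of a node or an edge, we denote the expected sums per variable by
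\[
\Sv\, g(v)=\E\Bigl[g(o)+\frac1K\sum_{a\sim o}g(a)\Bigr],\qquad \Se\, g(e)=\E\sum_{e\ni o}g(e).
\]
For functions that do not depend on the location of the root, unimodularity gives
\begin{equation}\label{eq:mtp}
\Sv\sum_{e\ni v}g(v,e)=\Se\sum_{v\in e}g(v,e).
\end{equation}
The cost of the process is $\cE(\mu)=\Sv\,\theta_v$, where $\theta_u=\theta_0(\sigma_u)$ at a variable.

Let $\mu^w$ be obtained from $\mu$ by giving the edges i.i.d.\ offsets $U_e$, uniform on $\{0,\frac1w,\dots,\frac{w-1}w\}$ and \emph{independent of the spins}. Let $\mu^\infty$ be the same with offsets uniform on $[0,1]$. In the rest of this section we work under $\mu^\infty$. Define heights by $x(o)=0$ and $x(u)-x(a)=U_e$ for $e=au$. Let $\cT$ be the $\sigma$-algebra of the tree and its offsets, without the spins, and put
\[
\cF_t=\cT\vee\sigma(\sigma_u:x(u)<t),\qquad \cZ=\bigcap_t\cF_t .
\]
Moving the root changes all heights by the same constant. So $\cZ$ does not depend on the root, and by unimodularity neither does the conditional law of the spins given $\cT$ or $\cZ$.

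Fix $R\ge1$. Let $B_v$ be the set of variables within distance $R$ of $v$, and let $A_e=B_v\cap B_{v'}$ for $e=vv'$. For $\cG\in\{\cT,\cZ\}$, write $H_\cG$ for the entropy of the conditional law given $\cG$. Define
\begin{align*}
F_R(\cG)&=\Sv\, H_\cG(\sigma_{B_v})-\Se\, H_\cG(\sigma_{A_e}),\\
h_R&=H\bigl(\sigma_o\mid\cT,(\sigma_u:u\in B_o,\ x(u)<0)\bigr),\qquad h=H(\sigma_o\mid\cF_0).
\end{align*}
By martingale convergence, $h_R\downarrow h$ as $R\to\infty$.

\begin{definition}[Approximating Sequence]
A deterministic sequence of instances $G_k$ with parameters $(w_k,L_k,N_k)$ is \emph{approximating} if:
\begin{itemize}
\item $w_k\to\infty$ and $L_k/w_k\to\infty$;
\item $G_k$, rooted at a uniform variable, converges locally to the tree with offsets uniform on $[0,1]$;
\item the mean squared degree of the variables is bounded;
\item for every $R$, the fraction of variables whose ball of radius $RL_k$ is not a tree tends to $0$.
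\end{itemize}
Given assignments $\sigma_k$, we say that $(G_k,\sigma_k)$ \emph{approximates} $\mu$ if in addition it converges locally to $\mu^\infty$.
\end{definition}

\subsection{The Process to Be Imitated}\label{sec:target}

\begin{proposition}\label{prop:target}
For every convex model and $\beta>0$ there is a spin process $\mu$ with the following properties, where $s=\phi(\beta)+\beta\cE(\mu)$.
\begin{itemize}
\item[A.] $s\le F_R(\cT)$ for all $R\ge1$.
\item[B.] Some sequence $(G_k,\sigma_k)$ approximates $\mu$ and has $\frac1{n_k}\log Z_\beta(G_k)\to\phi(\beta)$.
\end{itemize}
\end{proposition}

The proof is in Appendix~\ref{app:target}. Convexity is used there to make the spins independent of the offsets. It plays no role in the next three subsections.

\subsection{Integration Across the Front}\label{sec:front}

\begin{lemma}\label{lem:front}
For every spin process and every $R\ge1$ we have $F_R(\cZ)\ge h$.
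\end{lemma}
\begin{IEEEproof}
Until the last step, fix the tree without its offsets, and let all entropies be averaged over offsets and spins. Let $0<\delta<1$. For a finite set $C$ of variables and any set $V$ of variables, define
\[
J(C,V)=\frac1\delta\int_{\mathbb R}I\bigl(\sigma_C\,;\,(\sigma_u:u\in V,\ t\le x(u)<t+\delta)\bigm|\cF_t\bigr)\,dt .
\]
This quantity increases with $C$ and with $V$, and it does not depend on which node has height zero. If $V$ contains all variables, the integrand is $H(\sigma_C|\cF_t)-H(\sigma_C|\cF_{t+\delta})$. By reverse martingale convergence,
\begin{equation}\label{eq:total}
J(C,\text{all})=H(\sigma_C\mid\cZ).
\end{equation}

Let $v$ have neighbors $v_1,\dots,v_d$. Let $V_i$ be the set of variables in the branch at $v$ that contains $v_i$. Let $V_0=\{v\}$ if $v$ is a variable, and $V_0=\emptyset$ otherwise. We claim that for every $Y\subset\{0,\dots,d\}$,
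\begin{equation}\label{eq:add}
\Bigl|J\Bigl(C,\bigcup_{i\in Y}V_i\Bigr)-\sum_{i\in Y}J(C,V_i)\Bigr|\le 8d(d+1)\,\delta\,|C|\log q .
\end{equation}

To prove this, normalize $x(v)=0$. Let $\Psi(t_0,\dots,t_d)$ be the entropy of $\sigma_C$ given the offsets, the spin in $V_0$ if $t_0>0$, and the spins of all $u\in V_i$ with $x(u)-x(v_i)<t_i$, for $1\le i\le d$. The function $\Psi$ is non-increasing in each argument. The revealed sets do not involve the offsets at $v$, and the spins are independent of all offsets. Therefore, with
\[
g(t_0,\dots,t_d)=\E\,\Psi\bigl(t_0,t_1-x(v_1),\dots,t_d-x(v_d)\bigr),
\]
we have
\[
\delta\, J\Bigl(C,\bigcup_{i\in Y}V_i\Bigr)=\int\bigl[g(t\one)-g(t\one+\delta\one_Y)\bigr]dt .
\]
Let $\Delta_i$ be the forward difference of step $\delta$ in coordinate $i$. Telescoping gives
\[
g(t\one+\delta\one_Y)-g(t\one)-\sum_{i\in Y}\Delta_ig(t\one)
=\sum_{\substack{i,j\in Y\\ j<i}}\Delta_i\Delta_j\,g(t\one+\delta\one_{Y\cap[0,j)}).
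\]
The heights $x(v_i)$ are independent and uniform on intervals of length one. So for $i\ge1$, the operator $\Delta_i$ replaces a uniform law by a signed measure of mass $0$ and $L^1$ norm $2\delta$.

All arguments of $\Psi$ that occur lie in $[t-2,t+2]$. There $\Psi$ varies by at most $\omega(t)=\Psi((t-2)\one)-\Psi((t+2)\one)$, and $\int\omega\le4|C|\log q$. A term with $j\ge1$ is therefore at most $4\delta^2\omega(t)$ in absolute value. A term with $j=0$ vanishes unless $-\delta<t\le0$, and it is then at most $4\delta|C|\log q$. Each of the at most $d(d+1)/2$ terms thus has integral at most $16\delta^2|C|\log q$. This proves \eqref{eq:add}.

For $e\ni v$, let $V_{v,e}$ be the branch at $v$ that lies beyond $e$. By \eqref{eq:total} and \eqref{eq:add},
\[
H(\sigma_{B_v}|\cZ)=J(B_v,V_0)+\sum_{e\ni v}J(B_v,V_{v,e})+O(\delta).
\]
For $e=vv'$, the set $V_{v',e}$ is the union of all the sets $V_i$ at $v$ other than $V_{v,e}$. Applying \eqref{eq:add} twice at $v$ gives
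\[
H(\sigma_{A_e}|\cZ)=J(A_e,V_{v,e})+J(A_e,V_{v',e})+O(\delta).
\]
The implied constants are polynomial in the size of a finite ball, so they are integrable over the tree. We have $J(B_v,V_{v,e})\ge J(A_e,V_{v,e})$. If $v$ is a variable, then
\[
J(B_v,V_0)=\frac1\delta\int_{-\delta}^0H(\sigma_v|\cF_t)\,dt\ge H(\sigma_v|\cF_0).
\]
Averaging over the tree and using \eqref{eq:mtp}, we obtain $F_R(\cZ)\ge h-O(\delta)$. Now let $\delta\to0$.
\end{IEEEproof}

\subsection{Simulation Without Error Propagation}\label{sec:sim}

If spins are sampled one after another from slightly wrong conditional laws, the errors may be amplified along the chain. We prevent this by letting a few edges \emph{break}. A broken edge no longer relays values. It invents them, in such a way that each endpoint receives exactly the input law it was designed for.

Consider a finite factor graph. Each variable $u$ has a time in $\{0,\dots,L-1\}$ and a subtree $S_u\ni u$ of depth at most $R$ from $u$. Assume that the subtrees of distinct variables with equal times are disjoint. In this subsection put
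\[
B_v=\{u:v\in S_u\},\qquad A_e=\{u:e\in S_u\}.
\]
These sets are totally ordered by time. A variable $u\in B_v\setminus\{v\}$ \emph{arrives at $v$ through $e$} if $e$ is the last edge of the path from $u$ to $v$ in $S_u$. Each $u\in A_e$ arrives through $e$ at exactly one endpoint of $e$.

Suppose that two families of probability kernels are given. For each variable $u$, the kernel $p_u$ gives a law for $\sigma_u$ as a function of the earlier spins of $B_u$. For each edge $e$ and each $u\in A_e$, the kernel $p_{e,u}$ gives a law for $\sigma_u$ as a function of the earlier spins of $A_e$. Put $p_a=1$ for constraints, and define
\begin{equation}\label{eq:laws}
\kappa_{v,e}=\prod_{u\text{ arrives at }v\text{ through }e}p_{e,u},\qquad
P_e=\prod_{v\in e}\kappa_{v,e},\qquad Q_v=p_v\prod_{e\ni v}\kappa_{v,e}.
\end{equation}
Then $P_e$ is a law on $\Sigma^{A_e}$ and $Q_v$ is a law on $\Sigma^{B_v}$. Let $\delta_{v,e}$ be the total variation distance between $P_e$ and the marginal of $Q_v$ on $A_e$.

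\begin{lemma}[Exact Simulation]\label{lem:sim}
Let $0<\eta<1$. There is a local randomized protocol that gives each node a view $X_v\in\Sigma^{B_v}$, outputs $\hat\sigma_u=X_u(u)$, and has the following properties.
\begin{itemize}
\item[A.] If the ball of radius $4RL$ around $v$ is a tree, then $X_v$ has law exactly $Q_v$. Moreover, for each edge $e=vv'$,
\[
\Pr\{X_v\ne X_{v'}\text{ on }A_e\}\le3\eta+2(\delta_{v,e}+\delta_{v',e})/\eta .
\]
\item[B.] $H(\hat\sigma)\ge\sum_u\E\, H\bigl(p_u(\cdot\mid X_u)\bigr)$.
\end{itemize}
\end{lemma}

The bound in part A depends neither on $L$ nor on the number of symbols that cross the edge.

\begin{IEEEproof}
\emph{The nodes.} At its time, a variable $u$ samples $X_u(u)$ from $p_u$, given the earlier entries of its view. This symbol is then passed outward along $S_u$. Each node records the symbol delivered to it and emits that symbol on its remaining edges in $S_u$. An edge may deliver a symbol different from the one emitted.

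\emph{The edges.} Fix $e=vv'$. The symbols that an endpoint has so far emitted or received on $e$ form its \emph{transcript}, which is a word $y$ indexed by an initial segment of $A_e$. Let $\kappa_{v,e}(y)$ be the product of those factors of $\kappa_{v,e}$ that belong to this segment.

Let $\lambda_{v,e}(y)$ be the probability that $v$ emits its symbols of $y$ in the following experiment: it is fed the other symbols of $y$ on $e$, and each other edge $e'\ni v$ delivers symbols according to $\kappa_{v,e'}$. Then
\begin{equation}\label{eq:factor}
Q_v(y)=\kappa_{v,e}(y)\lambda_{v,e}(y),\qquad P_e(y)=\kappa_{v,e}(y)\kappa_{v',e}(y).
\end{equation}
If the symbol following $y$ travels from $v$ to $v'$, then $\sum_b\kappa_{v',e}(yb)=\kappa_{v',e}(y)$. If it travels the other way, then $\kappa_{v',e}(yb)=\kappa_{v',e}(y)$.

Call $y$ \emph{admissible} if the inequalities
\[
(1-\eta)\lambda_{v,e}\le\kappa_{v',e},\qquad(1-\eta)\lambda_{v',e}\le\kappa_{v,e}
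\]
hold at $y$ and at all its prefixes. Define
\[
m_{v'}(y)=(1-\eta)\lambda_{v,e}(y)\one\{y\text{ admissible}\},\qquad
r_{v'}(y)=\kappa_{v',e}(y)-m_{v'}(y)\ge0,
\]
and define $m_v$ and $r_v$ symmetrically.

The edge starts out broken with probability $\eta$. While it is intact, both endpoints have the same transcript $y$. It then delivers an emitted symbol $b$ if $yb$ is admissible, and it breaks permanently otherwise. A broken edge, including one that has just broken, ignores the emitted symbol. If the receiver is $v'$ and has transcript $y$, the edge delivers $b$ with probability proportional to $r_{v'}(yb)$, and similarly if the receiver is $v$. If all these weights vanish, it delivers an arbitrary symbol.

\emph{One edge is exact.} Suppose that $v$ emits according to $\lambda_{v,e}$, and fix the symbols emitted by $v'$. The probability that $v'$ has transcript $y$ and the edge is intact is $m_{v'}(y)$. We show by induction on the length of $y$ that the total probability of the transcript $y$ at $v'$ is $\kappa_{v',e}(y)$.

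A symbol emitted by $v'$ changes neither of these two quantities. Suppose instead that the next symbol travels to $v'$. The probability that $v'$ has transcript $y$ and receives this symbol from a broken edge is
\[
\kappa_{v',e}(y)-\sum_bm_{v'}(yb)=\sum_br_{v'}(yb).
\]
So the transcript $yb$ has probability $m_{v'}(yb)+r_{v'}(yb)=\kappa_{v',e}(yb)$, as required. This holds for every fixed sequence emitted by $v'$. It therefore also holds when $v'$ chooses its symbols adaptively, using independent randomness. In other words, $e$ delivers to $v'$ according to $\kappa_{v',e}$.

\emph{A tree is exact.} On a finite tree, use induction on the size of the branch on the $v$ side of $e$. Every other edge $e'\ni v$ delivers to $v$ according to $\kappa_{v,e'}$, and distinct branches use independent randomness. So $v$ emits on $e$ according to $\lambda_{v,e}$, and $e$ delivers to $v'$ according to $\kappa_{v',e}$. It follows that every view $X_v$ has law $Q_v$, and that
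\begin{equation}\label{eq:intact}
\Pr\{e\text{ never breaks}\}=(1-\eta)\sum_{y\in\Sigma^{A_e}\text{ admissible}}\lambda_{v,e}(y)\lambda_{v',e}(y).
\end{equation}
On a general graph, influence travels at most $R$ edges per time step. We may therefore replace each edge leaving the ball of radius $RL+1$ around $v$ by an independent source that delivers according to its $\kappa$. This does not affect $v$ or its edges, and the same induction applies when that ball is a tree.

\emph{Few edges break.} For $P_e(y)>0$, put $\rho_v(y)=Q_v(y)/P_e(y)$. By \eqref{eq:factor}, this equals $\lambda_{v,e}(y)/\kappa_{v',e}(y)$. The minimal words with $|\rho_v-1|>\eta$ describe disjoint events. Their total $P_e$-probability is therefore at most $\eta^{-1}\sum|Q_v(y)-P_e(y)|\le2\delta_{v,e}/\eta$. The same holds for $v'$.

A full word of positive probability that has no such prefix, for either endpoint, is admissible because $(1-\eta)(1+\eta)\le1$. It also satisfies $\lambda_{v,e}\lambda_{v',e}=\rho_v\rho_{v'}P_e\ge(1-\eta)^2P_e$. Thus \eqref{eq:intact} is at least $1-3\eta-2(\delta_{v,e}+\delta_{v',e})/\eta$. This proves part A.

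Finally, condition on the seeds of all edges. The view of $u$ just before it samples is then a function of the outputs at earlier times, and $u$ samples with fresh randomness. By the chain rule, the conditional entropy of $\hat\sigma$ equals the sum in part B. Conditioning does not increase entropy, so part B follows.
\end{IEEEproof}

\subsection{From an Entropy Gap to an Algorithm}\label{sec:real}

Below, $C$ denotes constants that depend only on $K$, $\alpha$ and $q$.

\begin{proposition}\label{prop:real}
Let $\mu$ be a spin process, $R\ge1$, $\cG\in\{\cT,\cZ\}$, and $D=h_R-F_R(\cG)$. Then $D\ge0$. Moreover, for every $\epsilon>0$ there is a rule, which for each $(w,L)$ is a local linear-time algorithm, such that
\begin{align*}
\limsup_k\tfrac1{n_k}\E\,\cE_{G_k}(\hat\sigma)&\le\cE(\mu)+CD^{1/4}+\epsilon,\\
\liminf_k\tfrac1{n_k}H(\hat\sigma)&\ge h_R-CD^{1/4}-\epsilon .
\end{align*}
If $\cG=\cT$, this holds along every approximating sequence $G_k$. If $\cG=\cZ$, the rule also reads an assignment $\sigma_k$, and the bounds hold whenever $(G_k,\sigma_k)$ approximates $\mu$.
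\end{proposition}
\begin{IEEEproof}
\emph{Kernels on the tree.} Order the variables by height, and let $S_u$ be the ball of radius $R$ around $u$. The two definitions of $B_v$ and $A_e$ then agree. Let $p_u$ be the conditional law of $\sigma_u$ given $\cT$ and the earlier spins of $B_u$. Let $P_e$ and $P_v$ be the conditional laws of $\sigma_{A_e}$ and $\sigma_{B_v}$ given $\cG$, and let $p_{e,u}$ be the successive conditionals of $P_e$. Use uniform laws when conditioning on null events. Define $Q_v$ by \eqref{eq:laws}.

Evaluate these laws at the true spins. By \eqref{eq:mtp},
\[
\Sv[-\log Q_v]=h_R+\Se[-\log P_e]=h_R+\Se\, H_\cG(\sigma_{A_e}).
\]
Subtracting $\Sv H_\cG(\sigma_{B_v})$ gives
\[
\Sv\,\mathrm{KL}(P_v\,\|\,Q_v)=D .
\]
In particular $D\ge0$. The inequalities of Pinsker and Cauchy--Schwarz give
\[
\Sv\,(1+\deg v)\,\|P_v-Q_v\|_{\rm TV}\le C\sqrt D .
\]
Write $Q_v(\cdot)$ for expectation under $Q_v$. Since $P_e$ is a marginal of $P_v$, we conclude that
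\begin{equation}\label{eq:three}
\Sv\sum_{e\ni v}\delta_{v,e}\le C\sqrt D,\qquad
\Sv\, Q_v(\theta_v)\le\cE(\mu)+C\sqrt D,\qquad
\E\, Q_o\bigl(H(p_o)\bigr)\ge h_R-C\sqrt D .
\end{equation}

\emph{Local tables.} List the spins in order of height. Each kernel is then a finite array of numbers, which is a measurable function of the tree with its offsets. If $\cG=\cZ$, it is a function of the spins as well. For $\ell\ge R$, replace each array by its conditional expectation given the following data: the ball of radius $\ell$ around the variable or edge, the first $\ell$ binary digits of its offsets, the height order of its variables, and, if $\cG=\cZ$, its spins. Call the resulting arrays the \emph{tables}.

By martingale convergence, the tables tend to the kernels almost surely as $\ell\to\infty$. The left sides of \eqref{eq:three} are averages of bounded continuous functions of the arrays. They therefore change arbitrarily little when $\ell$ is large.

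\emph{The rule.} Fix a large $M$. In a finite instance, call a variable \emph{active} if its ball of radius $3\ell$ is a tree with at most $M$ nodes, no edge of this ball wraps around $\mathbb Z_L$, and the variables in it have distinct positions. Let $S_u$ be the ball of radius $R$ if $u$ is active, and let $S_u=\{u\}$ otherwise. The time of $u$ is its position. Subtrees with equal times are then disjoint.

Call a node \emph{regular} if all variables within distance $R$ of it are active. Use the tables at regular variables and at edges with a regular endpoint, and use uniform kernels elsewhere. If $\cG=\cZ$, the tables are looked up using $\sigma_k$. Now run the protocol of Lemma~\ref{lem:sim}. Every $B_v$ has at most $M$ elements, and no symbol passes through a node of degree greater than $M$. Thus the work per node and per edge is bounded.

\emph{Performance.} Along an approximating sequence, ties of position and wrapping edges affect a vanishing fraction of the balls of any fixed radius. So the number per variable of irregular nodes, and of edges incident to them, tends to $0$ as $k\to\infty$ and then $M\to\infty$. The same is true of the nodes at which the tree condition of Lemma~\ref{lem:sim} fails. Here the bound on squared degrees lets us pass from variables to constraints and edges.

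Digits and height comparisons are almost surely continuous under $\mu^\infty$. Hence the three averages in \eqref{eq:three}, computed over the regular nodes of $G_k$, approach their values on the tree as $k$, $M$ and $\ell$ tend to infinity in this order.

The entropy bound now follows from Lemma~\ref{lem:sim}. For the cost, note that a regular constraint $a$ has $\theta_a(\hat\sigma)=\theta_a(X_a)$ unless the views disagree on one of its edges. By Lemma~\ref{lem:sim} and \eqref{eq:three}, the expected number of such edges per variable is at most $C(\eta+\sqrt D/\eta)$, up to an arbitrarily small error. Take $\eta=D^{1/4}$ if $0<D<1$, and take $\eta$ small if $D=0$. For $D\ge1$ the claimed bounds are trivial.
\end{IEEEproof}

\subsection{Proofs of the Main Theorems}\label{sec:end}

\begin{IEEEproof}[Proof of Theorem \ref{thm:free}]
Take $\mu$, $s$ and $(G_k,\sigma_k)$ from Proposition~\ref{prop:target}. First apply Proposition~\ref{prop:real} with $\cG=\cZ$. By Lemma~\ref{lem:front}, the gap satisfies $D\le h_R-h$, which tends to $0$ as $R\to\infty$. Every random assignment of $G_k$ obeys the Gibbs variational inequality
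\[
H(\hat\sigma)-\beta\,\E\,\cE_{G_k}(\hat\sigma)\le\log Z_\beta(G_k).
\]
Divide by $n_k$ and let $k\to\infty$. Then let $R\to\infty$ and let the error in Proposition~\ref{prop:real} tend to $0$. We obtain $h-\beta\cE(\mu)\le\phi(\beta)$, that is, $h\le s$.

Proposition~\ref{prop:target} gives $s\le F_R(\cT)$, and Proposition~\ref{prop:real} gives $F_R(\cT)\le h_R$. Altogether,
\[
h\le s\le F_R(\cT)\le h_R .
\]
Since $h_R\downarrow h$, it follows that $h=s$ and $h_R-F_R(\cT)\to0$.

Now apply Proposition~\ref{prop:real} with $\cG=\cT$ and $R$ large. It gives a rule that reads only the instance and satisfies
\begin{equation}\label{eq:final}
\liminf_k\tfrac1{n_k}\bigl(H(\hat\sigma)-\beta\,\E\,\cE_{G_k}(\hat\sigma)\bigr)\ge s-\beta\cE(\mu)-\tfrac\epsilon4=\phi(\beta)-\tfrac\epsilon4
\end{equation}
along every approximating sequence.

Suppose that no $w_0$ works for this rule. Then for each $k$ the conclusion of the theorem fails at some $w_k\ge k$ and $L_k\ge kw_k$. The normalized performance of the rule on a random instance is uniformly integrable in $N$. So, along a subsequence of $N$, it is below $\phi(\beta)-\epsilon/2$ with probability bounded away from zero. Random instances converge locally in probability, and with high probability they have bounded mean squared degree. We can therefore choose one such instance for each $k$ so as to form an approximating sequence. This contradicts \eqref{eq:final}.
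\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem \ref{thm:ground}]
Apply Theorem~\ref{thm:free} with error $1$ and with $\beta>(1+\log q)/\epsilon$. We have $H(\hat\sigma|G)\le n\log q$ and $\phi(\beta)\ge-\beta\,\opt$. Therefore
\[
\limsup_N\tfrac1n\E\,\cE_G(\hat\sigma)\le\opt+(1+\log q)/\beta<\opt+\epsilon .
\]
The cost per variable is an average of local functions of the seeded graph, each bounded by one plus the degree. The balls around two uniform variables are asymptotically independent. Hence this average converges in $L^1$ to a constant, and the theorem follows.
\end{IEEEproof}

\appendices

\section{Interpolation}\label{app:interp}

Fix $\beta$, $w$ and $L$. We perturb the Gibbs measure by Poisson$(\gamma n)$ \emph{auxiliary factors}, each of weight $1-\frac12\one\{\sigma_u=\sigma_{u'}\}$. With probability $\tau$, such a factor picks $u$ and $u'$ independently and uniformly from all variables. Otherwise it picks a uniform position, and then picks $u$ and $u'$ independently and uniformly at that position.

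Let $\Phi(\tau)$ be $\frac1n\E\log Z$ for the perturbed system, and let $\phi_N^\gamma$ be its value when $w=L=1$. Let $\langle\cdot\rangle$ denote the average over independent samples $\sigma^1,\sigma^2,\dots$ from the perturbed Gibbs measure. For a law $\nu$ on the variables, let $\pi^r_\nu$ be the law of $(\sigma_u^1,\dots,\sigma_u^r)$ when $u\sim\nu$. Write $\pi^r_z$ when $\nu$ is uniform at position $z$, and $\bar\pi^r$ when $\nu$ is uniform on all variables.

Suppose that the intensity of a Poisson family of factors with random weight $\psi$ increases at unit rate. Then $\E\log Z$ changes at rate
\begin{equation}\label{eq:deriv}
\E\log\langle\psi\rangle=-\sum_{r\ge1}\frac1r\,\E\Bigl\langle\prod_{l=1}^r\bigl(1-\psi(\sigma^l)\bigr)\Bigr\rangle .
\end{equation}
The series converges geometrically. If the arguments of the factor are drawn independently from $\nu$, the $r$th expectation equals $\E\langle\Gamma_r(\pi_\nu^r)\rangle$ for a constraint, and $2^{-r}\E\langle\|\pi_\nu^r\|_2^2\rangle$ for an auxiliary factor. Both are convex in $\nu$.

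To \emph{merge} families of the same kind, with intensities $c_i$ and laws $\nu_i$, is to replace them by one family with intensity $\sum c_i$ and law $\sum c_i\nu_i/\sum c_i$. Interpolating the intensities linearly and using \eqref{eq:deriv}, we see that merging cannot decrease $\E\log Z$.

Merging two disjoint uncoupled systems shows that $N\phi_N^\gamma$ is superadditive. So $\phi_N^\gamma$ converges. The coupled system with $\tau=0$ arises from $L$ disjoint uncoupled systems by splitting each family of constraints into $w$ equal parts and merging within windows. Further merging leads to $\tau=1$, and then to the uncoupled system of size $NL$. Thus
\begin{equation}\label{eq:sandwich}
\phi_N^\gamma\le\Phi(0)\le\Phi(1)\le\phi_{NL}^\gamma .
\end{equation}

\begin{IEEEproof}[Proof of Lemma \ref{lem:static}]
Equation \eqref{eq:sandwich} with $\gamma=0$ shows that $\frac1n\E\log Z_\beta$ converges to a limit independent of $w$ and $L$. We have $0\le\log Z_\beta+\beta\min\cE_G\le n\log q$. So $\frac1n\E\min\cE_G$ converges to $\opt=-\lim_{\beta\to\infty}\phi(\beta)/\beta$, and $\phi(\beta)\ge-\beta\,\opt$. One constraint changes $\log Z_\beta$ by at most $\beta$ and $\min\cE_G$ by at most $1$. By the Poisson Poincar\'e inequality, both have variance $O(n)$.
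\end{IEEEproof}

For $\gamma>0$, equation \eqref{eq:deriv} gives
\[
\Phi'(\tau)=\gamma\sum_{r\ge1}\frac{2^{-r}}{rL}\sum_z\E\bigl\langle\|\pi_z^r-\bar\pi^r\|_2^2\bigr\rangle .
\]
By \eqref{eq:sandwich}, $\int_0^1\Phi'\to0$ for each fixed $\gamma$. A diagonal argument yields $\gamma_N\to0$ and $\tau_N\in[0,1]$ such that
\begin{equation}\label{eq:sync}
\E\bigl\langle\|\pi_z^r-\bar\pi^r\|_2^2\bigr\rangle\to0\qquad\text{for all }r\text{ and }z .
\end{equation}
We use these parameters from now on.

\section{Construction of the Process}\label{app:target}

Here we prove Proposition~\ref{prop:target}. The parameters $w$ and $L$ are fixed until the last subsection. As before, $G$ denotes the instance \emph{without} its auxiliary factors. Let $\Lambda_z(G,\sigma)$ be the law of $(G,\sigma)$, with offsets but without absolute positions, rooted at a uniform variable of position $z$. Let $\sigma^*$ be a sample from the perturbed Gibbs measure, and write $\Lambda_z=\Lambda_z(G,\sigma^*)$.

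\subsection{The Spins Are Independent of the Offsets}

\begin{lemma}\label{lem:homog}
Let $f$ be a bounded function of the ball of radius $2\ell$, and let $\bar f$ be its average over freshly drawn offsets. Then $\Lambda_zf-\Lambda_0\bar f\to0$ in $L^2$ for every $z$.
\end{lemma}
\begin{IEEEproof}
Choose two independent uniform roots at prescribed positions. Their balls converge in law to two independent balls of the tree with i.i.d.\ offsets. Call a ball without its offsets and positions a \emph{shape}. We will show that, given two disjoint tree balls, the conditional law of their spins is within $o(1)$ of a law that depends only on $N$ and the two shapes. It follows that $\E[\Lambda_zf\,\Lambda_{z'}f']$ depends, up to $o(1)$, only on $N$, $\bar f$ and $\bar f'$. Expanding the square then proves the lemma.

Condition on the two balls. Call their variables at distance $2\ell$ from the root \emph{boundary} variables, and call the other ones \emph{interior}. With probability $1-o(1)$ no auxiliary factor touches an interior variable, and we condition on this as well. Delete the constraints of the balls. By the independence property of Poisson processes, what remains is the original system conditioned on the interior variables being isolated. Write $\langle\cdot\rangle'$ for its Gibbs average.

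Under $\langle\cdot\rangle'$ the interior spins are independent, with law proportional to $e^{-\beta\theta_0}$. So the Gibbs probability of a given spin pattern on the balls, before the deletion, has the form
\[
\frac{\langle g_1\rangle'}{\langle g_2\rangle'}=\sum_{j\ge0}\langle g_1\rangle'\bigl(\langle1-g_2\rangle'\bigr)^j .
\]
Here $g_1$ and $g_2$ are functions of the boundary spins that depend only on the shapes and the pattern. They satisfy $0\le g_1\le g_2\le1$, and $g_2$ is bounded away from zero. The series therefore converges uniformly.

Term $j$ is the Gibbs average of a function of $r=j+1$ samples at the boundary variables. The non-interior variables at each position are exchangeable. So, up to $O(1/N)$, the expectation of this term is that of $\langle p\rangle'$. Here $p$ is a fixed multilinear form, evaluated at the vectors $\pi_z^r$ of the positions of the boundary variables.

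The quantity $\langle p\rangle$ is invariant under permutations within positions. For such a quantity, conditioning on given variables being isolated amounts, up to $o(1)$, to weighting by a product of the fractions of isolated variables at their positions. Each fraction tends to $e^{-K\alpha}$ in probability, so the conditioning can be dropped. By \eqref{eq:sync}, we can then replace every $\pi_z^r$ by $\bar\pi^r$. The result no longer depends on any position.
\end{IEEEproof}

\subsection{Many Assignments Have the Same Statistics}

The random vector $(\Lambda_z)_z$ is tight. Pass to a subsequence of $N$ along which it converges in law. The average of the $\Lambda_z$ is unimodular, and unimodularity is preserved under weak limits. By Lemma~\ref{lem:homog}, the limit law is therefore supported on vectors $(\mu^w,\dots,\mu^w)$ with $\mu$ a spin process. Fix one vector in the support, and call its process $\mu_{w,L}$.

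For an open neighborhood $\cO$ of this vector, let
\[
\cS=\{\sigma:(\Lambda_z(G,\sigma))_z\in\cO\}.
\]
Then $\E\langle\one_\cS\rangle$ is bounded away from zero. So there is a $c>0$ such that $\langle\one_\cS\rangle\ge c$ with probability at least $c$.

With high probability there are $o(n)$ auxiliary factors, and then
\[
\langle\one_\cS\rangle\le e^{o(n)}\sum_{\sigma\in\cS}e^{-\beta\cE_G(\sigma)}\big/Z_\beta(G).
\]
The cost per variable is the average of a nonnegative local function. Thus, on $\cS$, it is at least $\cE(\mu_{w,L})$ minus an error that vanishes as $\cO$ shrinks. By Lemma~\ref{lem:static}, for every $\epsilon>0$ and every small enough $\cO$,
\begin{equation}\label{eq:many}
|\cS|\ge\exp\bigl(n(\phi(\beta)+\beta\cE(\mu_{w,L})-\epsilon)\bigr)
\end{equation}
with probability bounded away from zero along the subsequence.

\subsection{The First Moment Bound}

Fix $R$ and an integer $m\ge K+R+2$. Give each node an independent \emph{tag} of $m$ fair bits. We describe neighborhoods by messages, in the spirit of \cite{BC}.

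A node of degree greater than $m$ always sends the symbol $*$. Any other node sends along $e$, in round $0$, its tag, its cost function if it is a constraint, and the slot of $e$. In round $j+1$ it sends the same data together with the multiset of round-$j$ messages received on its other edges.

The \emph{color} $c_e$ consists of the messages on $e$, in both directions, in rounds $0,\dots,m$. Put $c_v=*$ if $\deg v>m$. Otherwise let $c_v$ consist of the kind and tag of $v$ and the multiset of colors of its edges. These data range over finite sets that do not depend on $w$, $L$ or $N$.

Call $e$ \emph{resolved} if its color shows that, up to distance $R+1$, all nodes have degree at most $m$ and all tags are distinct. Let $y_e$ be $\sigma_{A_e}$, listed in order of tags, if $e$ is resolved, and let $y_e$ be empty otherwise. Let $y_v$ consist of $(y_e)_{e\ni v}$ and, if $v$ is a variable, $\sigma_v$. Resolved edges at $v$ have distinct colors, so $y_v$ can be indexed by colors. For a spin process $\mu$ define
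\[
F_{R,m}(\mu)=H_{\rm node}-H_{\rm edge},\qquad
H_{\rm node}=\Sv[-\log\mu(y_v|c_v)],\quad H_{\rm edge}=\Se[-\log\mu(y_e|c_e)],
\]
where the conditional laws are taken under $\Sv$ and $\Se$ respectively.

\begin{lemma}\label{lem:count}
$\phi(\beta)+\beta\cE(\mu_{w,L})\le F_{R,m}(\mu_{w,L})$.
\end{lemma}
\begin{IEEEproof}
The \emph{extended color} of an edge is its color together with the positions of its two endpoints. Number the half-edges at each variable in random order. Condition on the nodes, with their positions, degrees, cost functions and tags, and on the extended color of every half-edge.

Consider any matching of variable half-edges to slots that respects extended colors. By induction on the round, it reproduces all the messages. All these matchings have the same prior probability. The conditional law of the graph is therefore given by independent uniform matchings, one for each extended color.

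Let $\epsilon>0$. Let $\tilde\mu(y_v|c_v)$ be a strictly positive kernel, close enough to $\mu_{w,L}(y_v|c_v)$ that $\Sv[-\log\tilde\mu]<H_{\rm node}+\epsilon$. Call an array $(y_v)_v$ \emph{good} if both of the following hold:
\begin{itemize}
\item $\sum_v-\log\tilde\mu(y_v|c_v)\le n(H_{\rm node}+\epsilon)$;
\item the number of variable half-edges with each extended color and each value of $y_e$ is within $\epsilon'n$ of its value under $\mu_{w,L}^w$ with a uniform root position.
\end{itemize}
Here $\epsilon'>0$ is small. The products $\prod_v\tilde\mu(y_v|c_v)$ sum to one, so there are at most $e^{n(H_{\rm node}+\epsilon)}$ good arrays.

An array can come from an assignment only if matched half-edges carry the same $y_e$. The probability of this is at most the reciprocal of a product of multinomial coefficients, one for each extended color. Under $\mu_{w,L}^w$ with a uniform root position, the positions of the endpoints are independent of $(c_e,y_e)$. By Stirling's formula, the probability for a good array is therefore at most $e^{-n(H_{\rm edge}-\epsilon)}$, if $\epsilon'$ is small and $N$ is large. An assignment is determined by its array. Hence the expected number of assignments with a good array is at most $e^{n(F_{R,m}+2\epsilon)}$.

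Now restrict to the event, of probability $1-o(1)$, that the mean squared degree is at most $1+K\alpha+(K\alpha)^2$. Fix such a $G$ and some $\sigma\in\cS$. If $\cO$ is small, the expectations over tags of the sums and counts above lie strictly inside the required ranges, with a margin linear in $n$. Changing one tag changes each of them by a bounded amount, since nodes of large degree block all messages. So the array of $\sigma$ is good with probability at least $1/2$ over the tags.

The expectation of $|\cS|$ on this event is thus at most $2e^{n(F_{R,m}+2\epsilon)}$. Compare with \eqref{eq:many} and let $\epsilon\to0$.
\end{IEEEproof}

\subsection{Passage to Wide Windows}

\begin{IEEEproof}[Proof of Proposition \ref{prop:target}]
Take $w_k=k$ and $L_k=k^2$. All spin processes have the same law for the tree, so they form a compact set, and $\cE$ and $F_{R,m}$ are continuous on it. Let $\mu$ be a subsequential limit of $\mu_{w_k,L_k}$. By Lemma~\ref{lem:count}, $s\le F_{R,m}(\mu)$ for all $R$ and all large $m$.

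Let $m\to\infty$, taking the tags to be initial segments of infinite sequences of bits. Almost surely, every edge is eventually resolved. When all edges at $v$ are resolved, $y_v$ is equivalent to $\sigma_{B_v}$ given $c_v$. The data $c_v$ increase with $m$ and generate the tagged tree, and so do the data $c_e$.

Tags and offsets are independent of the spins. By martingale convergence, the entropies of the conditional laws of $y_v$ and $y_e$ therefore tend to $H_\cT(\sigma_{B_v})$ and $H_\cT(\sigma_{A_e})$. They are dominated by the integrable quantities $(1+\sum_{e\ni v}|A_e|)\log q$ and $|A_e|\log q$. Thus $F_{R,m}(\mu)\to F_R(\cT)$, which proves part A.

For part B, fix $k$ in the subsequence. By \eqref{eq:many}, the set $\cS$ is nonempty with probability bounded away from zero, however small $\cO$ is. With high probability as $N\to\infty$, we also have all of the following:
\begin{itemize}
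\item $|\frac1n\log Z_\beta(G)-\phi(\beta)|<1/k$;
\item the mean squared degree is at most $1+K\alpha+(K\alpha)^2$;
\item all but a fraction $1/k$ of the balls of radius $kL_k$ are trees.
\end{itemize}
Choose such an instance $G_k$ and some $\sigma_k\in\cS$, with $\cO$ shrinking as $k$ grows. Since $\mu_{w_k,L_k}^{w_k}\to\mu^\infty$, the sequence $(G_k,\sigma_k)$ approximates $\mu$.
\end{IEEEproof}

\end{document}
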